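\documentclass[reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\q}[1]{\mathcal{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}

\title{Soliton resolution for a class of nonlinear Klein-Gordon equations}
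\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the undamped equation $\partial_{tt}u-\Delta u+m^2u=f(u)$ in $\R^{1+d}$, $d\ge5$, for focusing nonlinearities that vanish below a threshold. Given any bound on the energy norm and on a H\"older norm, we prove that if the mass $m$ is small enough, then every solution obeying this bound converges in the energy space, as $t\to+\infty$, to the sum of a free wave and finitely many boosted solitons. We assume neither symmetry nor closeness to a multi-soliton, and the bound may allow any number of solitons. The main step is a Liouville theorem that excludes breathers and orbiting clusters of solitons without computing their radiation. It rests on a linear fact, proved by complex analysis: a positive source made of finitely many lumps, which does not radiate and does not spread, has an almost constant convex hull.
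\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

This paper concerns the large time behavior of real solutions of the nonlinear Klein-Gordon equation
\begin{equation}\label{NLKG}\tag{NLKG}
\partial_{tt}u-\Delta u+m^2u-f(u)=0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
with $d\ge5$ and $0<m\le1$. We set $F(s):=\int_0^sf$ and make two assumptions.
\begin{enumerate}
\item[(A)] $f$ is smooth, $f=0$ on $(-\infty,1]$, and $f>0$ on $(1,+\infty)$.
\item[(B)] If $Q$ is a positive radial solution of $\Delta Q+f(Q)=0$ tending to $0$ at infinity, then $\Delta\phi+f'(Q)\phi=0$ has no nonzero radial solution tending to $0$ at infinity.
\end{enumerate}
There is no growth condition on $f$. Assumption (B) is the usual nondegeneracy condition for an ODE, and it is mild. Let $h$ be any smooth function that vanishes on $(-\infty,0]$ and is positive elsewhere. Then
\begin{equation}\label{fc}
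f_c(u):=c^{-1}h\big(c(u-1)\big)
\end{equation}
satisfies (A) and (B) for almost every $c>0$. If $h$ is convex and $h(s)=s-1$ for $s\ge2$, this is true for every large $c$. See Appendix \ref{Ap}.

\medskip

Let $\eta=\mathrm{diag}(-1,1,\dots,1)$. For a solution $u$, the tensor
\[
\T^{\mu\nu}[u]:=\partial^\mu u\,\partial^\nu u-\eta^{\mu\nu}\q L,\qquad \q L:=\tfrac12(\partial^\mu u\,\partial_\mu u+m^2u^2)-F(u),
\]
is divergence free. Thus the energy $E[u]=\int\T^{00}dx$ and the momentum $P[u]=(\int\T^{0i}dx)_i=-\int\partial_tu\nabla u\,dx$ are conserved. We write $\vec u=(u,\partial_tu)$ and
\[
\|\vec u\|^2:=\int|\partial_tu|^2+|\nabla u|^2+m^2u^2 .
\]
By (A), the nonzero stationary solutions that tend to $0$ at infinity are positive. They are therefore radially decreasing about some point \cite{LN}, and this also holds for $m=0$. If $Q$ is one of them and $|v|<1$, a Lorentz boost produces the \emph{soliton}
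\begin{equation}\label{sol}
Q\big(A_v(x-vt)\big),\qquad A_v:=\Id+\frac{\gamma-1}{|v|^2}vv^T,\quad \gamma:=(1-|v|^2)^{-1/2}.
\end{equation}

\medskip

C\^ote and Mu\~noz \cite{CM} constructed solutions of nonlinear Klein-Gordon equations that converge to a sum of $N$ solitons with prescribed distinct velocities. Their result was extended to complex fields and excited states in \cite{BGL,CMa}. These multi-solitons were then classified by Friederich \cite{Fr} under a decay assumption, and by Chen and Jendrej \cite{CJ}, who also proved their conditional asymptotic stability in dimension three. The question behind these works is the \emph{soliton resolution conjecture}: up to a free wave, every bounded solution should behave like a multi-soliton.

For the energy critical wave equation, resolution is known in the radial case \cite{DKM,JL}, and along a sequence of times in general \cite{DJKM}; a recent preprint \cite{CHS} shows that nonradial profiles need not converge. For Klein-Gordon equations it is known in the presence of damping, for radial solutions \cite{BRS} and on the line \cite{CMY}. Without damping, the dynamics has been classified below and slightly above the energy of one ground state \cite{IMN,NS}. At higher energies there are decompositions into a free wave and an unidentified localized part (Soffer and Wu \cite{SW}, after Tao \cite{Tao} for the Schr\"odinger equation), and there is attraction to solitary waves when the nonlinearity acts at a fixed point (Komech and Komech \cite{KK}).

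The obstacle is that a mass allows localized solutions that oscillate in time and radiate extremely little, if at all. For small breathers the obstruction to existence is exponentially small \cite{SK,GGSZ}, and one expects the same for solitons in slow orbit around each other. All such objects have to be excluded. Our main result is the following.

\begin{thm}\label{MT}
Let $d\ge5$, assume \textup{(A)} and \textup{(B)}, and let $A>0$ and $\alpha\in(0,1)$. There exists $m_0>0$ with the following property. Let $0<m\le m_0$, and let $\vec u\in\q C([0,+\infty),H^1\times L^2)$ be a solution of \eqref{NLKG} such that
\begin{equation}\label{bound}
\forall t\ge0,\qquad \|\vec u(t)\|+\|u(t)\|_{\q C^\alpha(\R^d)}\le A .
\end{equation}
Then there exist a finite energy solution $u_L$ of $\partial_{tt}u_L-\Delta u_L+m^2u_L=0$, an integer $N\ge0$, solitons $R_1,\dots,R_N$ of the form \eqref{sol} with velocities $v_j$, and points $x_j(t)\in\R^d$ such that, as $t\to+\infty$,
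\[
\Big\|\vec u(t)-\vec u_L(t)-\sum_{j=1}^N\vec R_j\big(0,\cdot-x_j(t)\big)\Big\|\to0 ,
\]
$x_j(t)/t\to v_j$, and $|x_j(t)-x_k(t)|\to+\infty$ for $j\ne k$.
\end{thm}

The velocities need not be distinct. In particular the energy that is not radiated is quantized, $E[u]=\frac12\|\vec u_L\|^2+\sum_j\gamma_jE[Q_j]$, and every time periodic solution satisfying \eqref{bound} is stationary.

The constant $A$ is arbitrary, so the theorem covers any number of solitons, with large radiation. For the convex examples \eqref{fc}, for instance, the construction of \cite{CM} applied to the odd extension of $f$ yields $N$-solitons for every $N$. By interpolation they converge in all Sobolev norms, so for large times they satisfy \eqref{bound} with a constant $A$ independent of $m$.

Let us also state what is not proved. The mass $m_0$ depends on $A$ and is not explicit. The H\"older bound in \eqref{bound} is an assumption. Dimensions $d\le4$ and the pure power nonlinearities of \cite{CM} are not covered: the threshold and the sign in (A) are used in an essential way.

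\medskip

We now outline the proof. As in the Liouville approach of Martel and Merle \cite{MM}, and in \cite{DKM}, we classify the solutions that arise as limits of $u$ and emit no radiation. For such a limit $U$, the source $f(U)$ consists of boundedly many lumps, which move slower than light.

The central point is linear. If a positive source of this kind does not radiate and spreads more slowly than any power of $t$, then its convex hull is constant in time up to a bounded error. To see this we continue the field to complex times, and we use Liouville's theorem for subharmonic functions to show that its multipole expansion converges in a region independent of $t$. Positivity then shows that no lump can lie deep in that region. Related ideas are the scattering support of Kusiak and Sylvester \cite{KS} and Schott's radiationless motions of a charged sphere \cite{Sch}.

Outside the convex hull the time frequencies of $U$ lie in $[-m,m]$, as in \cite{KK}. For small $m$, unique continuation then forces the outermost lump to be close to a static soliton. We remove the lumps one at a time and find that all of them are solitons that stay in place. Since solitons attract each other, there is only one.

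This gives the resolution along a sequence of times. To reach all times we use a Lyapunov functional of the type found in \cite{MMT,CM}, built on a concave weight in the spirit of \cite{Graf}. It reduces the problem to clusters of solitons with no excess energy. These spread at most logarithmically, so the same rigidity theorem applies to them.

\subsection*{Organization of this paper}
Section \ref{s2} collects the linear estimates and the spectral theory. Section \ref{s3} is devoted to nonradiative sources. In Section \ref{s4} we decompose $u$ into a free wave and nonradiative profiles, and in Section \ref{s5} we prove the rigidity results. Theorem \ref{MT} is proved in Section \ref{s6}. Constants may always depend on $d$, $f$ and $\alpha$, and $\B(x,r)$ denotes a ball.

\section{Linear theory}\label{s2}

\subsection{The free flow}

In this section $0\le m\le1$. Let $\Box_m:=\partial_{tt}-\Delta+m^2$, $\omega:=\sqrt{m^2-\Delta}$, and
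\[
W(t):=\frac{e^{it\omega}}{\omega},\qquad S(t):=\frac{\sin t\omega}{\omega},\qquad S_\pm g(t):=\int_{\mp\infty}^tS(t-s)g(s)\,ds .
\]
We identify $W$ and $S=\Im W$ with their kernels on $\R^{1+d}$, which are invariant under boosts. Note that $S_+g-S_-g=S*g$. We denote by $G_m$ the kernel of $\omega^{-2}$, so that $S_\pm g=G_m*g$ if $g$ does not depend on $t$.

For $m=1$, the kernel of $e^{it\omega}$ at the dyadic frequency $L$ is $O(L^d\jb{L^2t}^{-d/2})$ if $L\le1$, and it is
\begin{equation}\label{dyad}
O\big(\min\{L^d\jb{Lt}^{-(d-1)/2},\ L^{(d+2)/2}|t|^{-d/2}\}\big)
\end{equation}
if $L\ge1$; see \cite{GPW}. As $d\ge5$, scaling and summation give
\begin{equation}\label{disp}
\|W(t)\phi\|_{L^\infty}\le C\jb t^{-2}\|\phi\|_{W^{d,1}}\quad\text{uniformly in }m\in[0,1].
\end{equation}
For fixed $m>0$ the rate is $\jb t^{-5/2}$. By duality, $W*g$ and $S_\pm g$ are well defined distributions whenever $g\in L^\infty_tL^1_x$.

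We also use the explicit kernel. The distribution $W$ is the boundary value from $\Im t>0$ of $\q W(|x|^2-t^2)$, where
\[
\q W(q)=c_d\,(m/\sqrt q)^{\nu}K_\nu(m\sqrt q),\qquad \nu=\tfrac{d-1}2,
\]
and $\q W(q)=c_d'q^{-\nu}$ if $m=0$. In particular $S(t,x)=\sgn(t)\,k(t^2-|x|^2)$ for $|t|>|x|$, and the standard bounds on Bessel functions give, uniformly in $m$,
\begin{equation}\label{ker}
|k(\rho^2)|\le C\rho^{-5/2},\qquad |k'(\rho^2)|\le C\rho^{-7/2}\qquad(\rho\ge1).
\end{equation}

\subsection{Thin sets}

Throughout, $B\ge2$ is a constant and $\beta:=1-1/B$.

\begin{defi}
Let $\Sigma\subset\R^{1+d}$ be closed. A \emph{track} of $\Sigma$ is a $\beta$-Lipschitz curve $X:\R\to\R^d$ whose graph stays within distance $B$ of $\Sigma$. We say that $\Sigma$ is \emph{$B$-thin} if
\begin{enumerate}
\item[$(i)$] each set $\Sigma\cap([t,t+1]\times\R^d)$ is covered by at most $B$ unit balls, and
\item[$(ii)$] for each $(t,x)\in\Sigma$ there is a track with $|x-X(t)|\le B$.
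\end{enumerate}
The \emph{skeleton} of $\Sigma$ is $\Gamma(t):=\{X(t)\mid X\text{ is a track}\}$. The same definition is used on a half-line of times.
\end{defi}

The set $\Gamma(t)$ is compact, it is covered by $C(B)$ unit balls, and it is $\beta$-Lipschitz in $t$ for the Hausdorff distance. If a thin set is the union of two parts at distance greater than $2B$, then each part is thin.

\begin{lem}\label{count}
Let $\Sigma$ be $B$-thin, and let $\chi(t,x)$ be one of the functions $t-t_0\pm|x-x_0|$ or $t-t_0-v\cdot x$ with $|v|\le1$. For $\sigma\ge1$, the set $\q I$ of times $t$ such that $|\chi(t,x)|\le\sigma$ for some $(t,x)\in\Sigma$ is covered by $C(B)$ intervals of length $\sigma$.
\end{lem}

\begin{proof}
Along a track, $\chi$ increases at a rate between $1/B$ and $2$. Let $s,t\in\q I$, and let $X$ be a track with $|\chi(t,X(t))|\le\sigma+B$. Then
\[
|t-s|/B-C\sigma\le|\chi(s,X(s))|\le2|t-s|+C\sigma .
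\]
For fixed $s$, the numbers $\chi(s,X(s))$ lie in $C(B)$ intervals of length $2$. Hence the distances from any point of $\q I$ to the other points meet at most $n=C(B)$ of the intervals $[2^k\sigma,2^{k+1}\sigma)$, $k\ge0$.

A set with this property is bounded, and it is covered by $8^{n+1}$ intervals of length $\sigma$. This is clear if its diameter $D$ is at most $4\sigma$. Otherwise cut it into $8$ pieces of diameter at most $D/8$. Every point is at distance more than $2D/5$ from some other point, and this dyadic scale does not occur inside a piece. So each piece has the property with $n-1$, and we conclude by induction.
\end{proof}

Taking $\chi=t-t_0-v\cdot x$, we see that a boost of speed at most $\beta$ maps $B$-thin sets to $B'$-thin sets, where $B'$ depends only on $B$.

\begin{lem}\label{loc}
Let $h$ be supported in a $B$-thin set, with $\|h(s)\|_{L^2}\le1$ for $s\le t$. Let $\B=\B(x_0,1)$, and let $D$ be the distance from $(t,x_0)$ to $\supp h$. Then, with $C=C(B)$,
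\begin{gather}
\|S_+h(t)\|_{H^1(\B)}+\|\partial_tS_+h(t)\|_{L^2(\B)}\le C,\label{loc1}\\
\Big|\int\phi\,S_+h(t)\Big|\le C\jb D^{-5/4}\|\phi\|_{\q C^d}\qquad\text{for }\phi\in\q C^\infty_c(\B).\label{loc2}
\end{gather}
\end{lem}

\begin{proof}
We have $\|h(s)\|_{L^1}\le C$. Split $h(s,y)$, for $s\le t$, according to the value of $\sigma=t-s-|y-x_0|$. The part $\sigma<-4$ does not contribute. By Lemma \ref{count}, the part $|\sigma|\le4$ lives on a set of times of measure at most $C$. For this part, \eqref{loc1} follows from the energy and Sobolev inequalities, and \eqref{loc2} follows from \eqref{disp} because $\jb{t-s}\gtrsim\jb D$.

For $j\ge2$, the part $2^j<\sigma\le2^{j+1}$ lives on a set of times of measure at most $C2^j$. There $t-s\gtrsim\jb D$ and, for $x\in\B$, $(t-s)^2-|x-y|^2\gtrsim2^j(t-s)$. By \eqref{ker} the kernel is $O((2^j\jb D)^{-5/4})$ and its first derivatives are $O(2^{-7j/4})$. We sum over $j$.
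\end{proof}

\subsection{Spectral theory}

Let $\q Q_m(B)$ be the set of nonzero radial solutions of $Q=G_m*f(Q)$ such that $Q\le B$, and $Q\le1$ for $|x|\ge B$. By elliptic regularity, if $m_n\to m$ and $Q_n\in\q Q_{m_n}(B)$, then a subsequence converges to an element of $\q Q_m(B)$.

\begin{lem}\label{spec}
There is $m_1(B)>0$ such that the following holds for $0\le m\le m_1$. The set $\q Q_m(B)$ is finite, and for each $Q\in\q Q_m(B)$:
\begin{enumerate}
\item[$(i)$] If $0\le\kappa\le m$ and $0\ne\phi=G_\kappa*(f'(Q)\phi)$, then $\kappa=m$ and $\phi=a\cdot\nabla Q$ for a constant vector $a$.
\item[$(ii)$] If $z\in L^\infty(\R,L^2_{\rm loc})$ and $z=S_+(f'(Q)z)$, then $z=a\cdot\nabla Q$ for a constant vector $a$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove $(i)$ for $m=0$, by expanding $\phi$ in spherical harmonics. Degree $0$ is excluded by (B). The equation of degree $1$ has the positive solution $-Q'$. By Sturm comparison, this solution accounts for degree $1$, and higher degrees do not contribute.

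Suppose that $(i)$ fails for $m_n\to0$, with $Q_n$, $\kappa_n$, $\phi_n$. Then $\phi_n\in H^2$, since $d\ge5$. We may assume that $\phi_n$ is orthogonal to $\nabla Q_n$ in $L^2$: this is automatic if $\kappa_n\ne m_n$, and otherwise we subtract the projection. Normalize $\phi_n$ in $L^2(\B(0,B))$. Then $|\phi_n|+|\nabla Q_n|\le C\jb x^{2-d}$. A subsequence converges to a nonzero solution for $m=0$ that is orthogonal to $\nabla Q$, a contradiction. By $(i)$ the points of the compact set $\q Q_m(B)$ are isolated, so this set is finite.

For $(ii)$, consider the operators $\q K(t)=\mathbf 1_{t>0}S(t)f'(Q)$ on $L^2(\B(0,B))$. By \eqref{ker} they are integrable in $t$. Their Fourier transform $\hat{\q K}(\tau)$ is compact and is smooth for $\tau\ne\pm m$. For $|\tau|>m$, a fixed point of $\hat{\q K}(\tau)$ solves $(-\Delta-f'(Q))\phi=(\tau^2-m^2)\phi$ with a radiation condition. It vanishes by Rellich's theorem and unique continuation. For $|\tau|\le m$ we have $\hat{\q K}(\tau)\phi=G_\kappa*(f'(Q)\phi)$ with $\kappa^2=m^2-\tau^2$. By $(i)$, $\Id-\hat{\q K}(\tau)$ is thus invertible for all $\tau\ne0$. Hence the time spectrum of $z$ is contained in $\{0,\pm m\}$. As $z$ is bounded, it is a trigonometric polynomial in $t$, and $(i)$ applies to its coefficients.
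\end{proof}

\section{Nonradiative sources}\label{s3}

A \emph{source} is a nonzero function $g\ge0$ on $\R^{1+d}$, smooth with bounded derivatives, whose support is $B$-thin. It is \emph{nonradiative} if $W*g=0$, and its \emph{field} is then $V:=S_+g=S_-g$. We set
\[
\varrho(t):=B+\max_{x\in\Gamma(t)}|x| .
\]
This function is $\beta$-Lipschitz, and $g=0$ for $|x|>\varrho(t)$. The main result of this section is the following.

\begin{prop}\label{pin}
Let $0<m\le1$ and let $g$ be a nonradiative source.
\begin{enumerate}
\item[$(i)$] Let $0<a<1$. Assume that there are $c_0,C_0>0$ and $T_n\to+\infty$ such that $\varrho\le C_0T_n^a$ on a subset of $[-T_n,T_n]$ of measure at least $c_0T_n$. Then $\varrho(t)=O(\jb t^a)$ on $\R$.
\item[$(ii)$] Assume that $\varrho(t)=O(\jb t^a)$ for every $a>0$. Then the closed convex hull $K$ of the projection of $\supp g$ on $\R^d$ is compact, and
\[
\forall t\in\R,\qquad K\subset\conv\Gamma(t)+\B(0,C),
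\]
where $C$ depends only on $B$.
\end{enumerate}
\end{prop}

\subsection{Two lemmas}

The first lemma expresses the absence of radiation.

\begin{lem}\label{anal}
Let $0\le m\le1$. Let $g$ be real and smooth, with all derivatives in $L^\infty_tL^1_x$, and supported in a cone $|x|\le r_1+\beta|t|$. Assume $W*g=0$. Then there are $c,T_0>0$ such that $V=S_+g$ extends holomorphically to the complex ball of radius $2cT$ about each real point $z_0=(t_0,x_0)$ with $|x_0|=T\ge T_0$ and $|t_0|\le(1+c)T$.
\end{lem}

\begin{proof}
Fix $\beta<\beta_1<1$ and $c_1>0$ with $\beta_1(1+c_1)<1$. The function $\varphi(t,x)=|x|^2-\beta_1^2t^2$ is bounded above on $\supp g$. Let $T$ be large, $|t_0|\le(1+c_1)T$, and let $\delta>0$ be a small constant. For $z$ in the real ball $\B=\B(z_0,\delta T)$ and $z'\in\supp g$, put $\xi=z-z'$. Then $\varphi(z)\ge\varphi(z')$ and $|\xi|\gtrsim T$.

Call $\xi$ \emph{almost null} if $|\eta(\xi,\xi)|\le\e|\xi|^2$, where $\e$ is so small that this implies $\varphi(\xi)\gtrsim|\xi|^2$. Let $n=(\beta_1^2t_0,x_0)$. For almost null $\xi$ we have
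\begin{equation}\label{pc}
2\eta(n,\xi)=\varphi(\xi)+\varphi(z)-\varphi(z')+O(\delta T|\xi|)\gtrsim T|\xi| .
\end{equation}
Write $g=g_1+g_2$ with $g_1=g\mathbf 1_{t<t_0}$. If $\xi$ is timelike or almost null, its time component has the sign of $t_0-t'$. Therefore, on $\B$,
\[
V=S*g_1=\Im H,\qquad\text{where}\quad H:=W*g_1=-W*g_2 .
\]

Let $\q C$ be an open cone of small fixed aperture around $-n$, truncated at length $\delta T$. For $y\in\q C$ and $z'\in\supp g_1$, let
\[
q=\eta(\xi+iy,\xi+iy)=\eta(\xi,\xi)-\eta(y,y)+2i\eta(y,\xi).
\]
If $\xi$ is almost null, then $\Im q<0$ by \eqref{pc}. Otherwise $\Re q$ has the sign of $\eta(\xi,\xi)$. So $q$ stays in the slit plane $-3\pi/2<\arg q<\pi/2$. For future directed $\xi$, the prescription $t+i0$ defining $W$ also gives $\Im q<0$, so it selects this branch of $\q W$. As $z'\to\infty$ in $\supp g$, the real part of $\sqrt q$ stays bounded and $\q W(q)=O(|z'|^{-5/2})$. Hence $\int\q W(q)g_1(z')\,dz'$ is holomorphic in $\B+i\q C$, with distributional boundary value $H$.

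For $g_2$ the sign of the time component of $\xi$ is reversed, while \eqref{pc} is unchanged. So $H$ is also the boundary value of a function holomorphic in $\B-i\q C$. By the edge-of-the-wedge theorem \cite{Ru}, $H$ extends to a complex neighborhood of $z_0$ that depends only on $\B$ and $\q C$. By scaling and rotation, this neighborhood contains a ball of radius $2cT$. The extension of $V$ is $\frac1{2i}\big(H(z)-\overline{H(\bar z)}\big)$.
\end{proof}

The second lemma expresses positivity.

\begin{lem}\label{vis}
There is $\Lambda=\Lambda(B)$ with the following property. Let $g$ be a source, $I_0$ an open interval of length $\Lambda$, and $\rho\ge0$. Assume that a distribution $Z$ on $I_0\times\{|x|>\rho\}$ satisfies $\Box_mZ=g$ and vanishes for $|x|>\varrho(t)$. Then $\varrho\le\rho+200\Lambda$ on $I_0$.
\end{lem}

\begin{proof}
Otherwise $\varrho\ge\rho+199\Lambda$ on all of $I_0$.

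\smallskip\noindent
{\bf Step 1. An isolated outermost tube.} Let $\delta=\delta(B)$ be small, with $1/\delta$ an integer. Let $\q D(t)$ be the set of numbers $|x-y|$ and $\big||x|-|y|\big|$ with $x,y\in\Gamma(t)$. It is covered by $J=J(B)$ intervals of length $4$, and it is $2$-Lipschitz in $t$. Fix an integer $n>8J/\delta$, and put $L_i=B(8/\delta)^i$ and $\Lambda=L_n$.

At each time, $\q D(t)$ meets at most $J$ of the windows $[\delta L_i/2,2L_i]$, $1\le i\le n$. By averaging, there are an index $i$ and an interval $I\subset I_0$ of length $L_i$ in which the $i$-th window is met for a proportion of times less than $\delta/8$. Put $\lambda=\delta|I|\ge8B$. By the Lipschitz bound, $\q D(t)$ misses $[\lambda,|I|]$ for all $t\in I$.

Let $t_1$ be the center of $I$ and let $X$ be a track with $|X(t_1)|=\varrho(t_1)-B$. By continuity, $\varrho(t)-B-|X(t)|<\lambda$ on $I$. After a slight smoothing of $X$, we obtain for $t\in I$
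\[
Z=0\ \text{ if }|x|>|X(t)|+2\lambda,\qquad g=0\ \text{ if }2\lambda\le|x-X(t)|\le|I|/2 .
\]

\smallskip\noindent
{\bf Step 2. $Z$ vanishes around the tube.} Let $e=X(t_1)/|X(t_1)|$. Since $|X|\ge198|I|$ on $I$, $Z$ vanishes near the curve $X(t)+4\lambda e$.

Suppose that $Z$ vanishes near a curve $X(t)+p$, $t\in I'$, where $|p|=4\lambda$. The surfaces $|x-X(t)-p|=\sigma\vartheta(t)$, $0<\sigma<1$, are noncharacteristic when $|\vartheta'|<1-\beta$. Take $0\le\vartheta\le\lambda$ vanishing at the ends of $I'$. Holmgren's theorem shows that $Z=0$ for $|x-X(t)-p|<\lambda$ and $t\in I'$ at distance at least $2B\lambda$ from these ends. A bounded number of such steps reaches every $p$ with $|p|=4\lambda$. If $\delta$ is small, we get $Z=0$ for $3\lambda<|x-X(t)|<5\lambda$ and $|t-t_1|<|I|/4$.

\smallskip\noindent
{\bf Step 3. Positivity.} Restrict $Z$ and $g$ to the tube $|x-X(t)|<4\lambda$ and integrate in $x_2,\dots,x_d$. With $y=x_1-X_1(t_1)$, we obtain $\bar Z$ and $\bar g\ge0$, supported in $|y|\le3\lambda+\beta|t-t_1|$, such that
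\[
\partial_{yy}\bar Z-\partial_{tt}\bar Z-m^2\bar Z=-\bar g .
\]
After a mollification we may assume that they are smooth. We solve this equation in the direction of decreasing $y$, down to $y_0=-10\lambda$:
\[
\bar Z(t_1,y_0)=-\frac12\iint_{y-y_0>|t-t_1|}\mathrm I_0\Big(m\sqrt{(y-y_0)^2-(t-t_1)^2}\Big)\,\bar g(t,y)\,dt\,dy ,
\]
where $\mathrm I_0\ge1$ is the modified Bessel function. The formula applies because the region of integration meets the supports only for $|t-t_1|\le13B\lambda<|I|/4$. The left side is zero. The right side is negative, since $\supp g$ comes within distance $2B$ of $(t_1,X(t_1))$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{pin}}

\noindent
{\bf Step 1. Continuation of the multipoles.} Let $V_\ell(t,r)\in L^2(\mathbb S^{d-1})$ be the projection of $V(t,r\,\cdot)$ on the spherical harmonics of degree $\ell$. For $r>\varrho(t)$, the function $y=r^{(d-1)/2}V_\ell$ satisfies
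\[
\partial_{rr}y-\partial_{tt}y=\big(l(l+1)r^{-2}+m^2\big)y,\qquad l=\ell+\tfrac{d-3}2 .
\]
We view this as an evolution in $r$. Since $\varrho$ is $\beta$-Lipschitz, $V_\ell$ extends from $\{r>\varrho(t)\}$ to a unique solution $\tilde V_\ell$ on $\R\times(0,+\infty)$. For $T$ large, its value at $(t,r)$, $r\le T$, is determined by the data of $V_\ell$ on $[t-T,t+T]\times\{T\}$. The function $(T/r)^le^{m(T-r)}$ is a supersolution of the Volterra inequality given by d'Alembert's formula. Hence
\begin{equation}\label{side}
\|\tilde V_\ell(t,r)\|_{L^2}\le C_T(T/r)^\ell,\qquad 1\le r\le T,
\end{equation}
with $C_T$ independent of $\ell$. For real $t$ this holds with $T=2B\varrho(t)$, because then $\varrho<T$ on $[t-T,t+T]$.

By Lemma \ref{anal}, the data at radius $T\ge T_0$ are holomorphic and bounded for $|\Re t|\le(1+c)T$, $|\Im t|\le cT$. We solve the equation on each horizontal line of the $t$-plane. It follows that $\tilde V_\ell$ is an entire function of $t$, and that \eqref{side} holds for all complex $t$ with $|t|\le cT$.

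\smallskip\noindent
{\bf Step 2. A subharmonic function.} Fix $r_0\ge1$ and let
\[
\phi_0(t):=\limsup_{\ell\to\infty}\frac1\ell\log^+\|\tilde V_\ell(t,r_0)\|_{L^2},\qquad t\in\C .
\]
We use standard facts of potential theory, for which we refer to \cite{Ra}. The upper semicontinuous regularization $\phi$ of $\phi_0$ is subharmonic, and $\phi=\phi_0$ outside a polar set, which has zero length. By Step 1,
\[
0\le\phi(t)\le\log^+|t|+C\ \text{ on }\C,\qquad \phi(t)\le\log(2B\varrho(t))\ \text{ for a.e. }t\in\R .
\]
The function $M(T)=\max_{|t|\le T}\phi$ is convex in $\log T$.

Under the assumption of $(i)$, $\phi\le a\log T_n+C$ on a compact subset of $[-T_n,T_n]$ of length at least $c_0T_n/2$. This set has capacity at least $c_0T_n/8$, so its Green function with pole at infinity is at most $\log(16/c_0)$ for $|t|\le T_n$. The Bernstein-Walsh inequality gives $M(T_n)\le a\log T_n+C$. By convexity,
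\begin{equation}\label{MT1}
M(T)\le a\log T+C\qquad(T\ge1).
\end{equation}
Under the assumption of $(ii)$ this holds for every $a>0$, so $\phi$ is constant. If moreover $r_0>\inf\varrho$, then $\tilde V_\ell(t,r_0)=V_\ell(t,r_0)$ is bounded uniformly in $\ell$ on some real interval, and $\phi\equiv0$.

\smallskip\noindent
{\bf Step 3. Summation.} Let $T\ge\max(T_0,2r_0)$, $\tau_0=cT/2$, and let $t_0$ be real with $|t_0|\le\tau_0$. On the rectangle $|\tau|\le\tau_0$, $r_0\le r\le T$, the function $h(\tau,r)=\tilde V_\ell(t_0+i\tau,r)$ solves the elliptic equation
\[
\Big(\partial_{\tau\tau}+\partial_{rr}+\frac{d-1}r\partial_r-\frac{\ell(\ell+d-2)}{r^2}\Big)h=m^2h .
\]
The operator on the left annihilates the positive functions
\[
r^{2-d-\ell},\qquad r^\ell,\qquad r^\ell\big((\tau\pm\tau_0)^2+r^2\big)^{-\ell-(d-1)/2}.
\]
Let $\e>0$. By Hartogs' lemma, $\|h\|_{L^2}\le e^{\ell(M(T)+\e)}$ on the side $r=r_0$ for large $\ell$, uniformly in $t_0$. On the three other sides we have \eqref{side}. The maximum principle, applied to each scalar component of $h$, yields
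\[
\|\tilde V_\ell(t_0,r)\|_{L^2}\le C_T\Big[\Big(\frac{e^{M(T)+\e}r_0}r\Big)^\ell+\Big(\frac{4r}{c^2T}\Big)^\ell\Big].
\]
We take $T=C(r+|t_0|+T_0)$ with $C$ large. In case $(i)$ we choose $r_0=1$ and use \eqref{MT1}: the series $\tilde V=\sum_\ell\tilde V_\ell$ converges in $L^2_{\rm loc}$ on a region $|x|>C'\jb t^a$. In case $(ii)$ it converges on $|x|>r_0$, where $r_0=1+\inf\varrho$.

\smallskip\noindent
{\bf Step 4. Conclusion.} In the region of convergence, $Z=V-\tilde V$ satisfies $\Box_mZ=g$ and vanishes for $|x|>\varrho(t)$. Lemma \ref{vis} gives $(i)$. In case $(ii)$ it gives $\sup\varrho\le\inf\varrho+C(B)$, so $K$ is compact. This inequality holds for every choice of the origin of $\R^d$. Sending the origin to infinity in the direction $-\theta$, $|\theta|=1$, we get $\max_K\theta\cdot x\le\max_{\Gamma(t)}\theta\cdot x+C(B)$ for all $t$. This proves $(ii)$. \qed

\subsection{Confined sources}

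\begin{lem}\label{band}
Let $m>0$ and let $g$ be a nonradiative source supported in $\R\times(K_1\cup K_2)$, where $K_1$, $K_2$ are disjoint compact convex sets, one of which may be empty. Then $|\partial_tV|\le m\|V\|_{L^\infty}$ outside $\R\times(K_1\cup K_2)$, and $W*(g\mathbf 1_{K_i})=0$ for $i=1,2$.
\end{lem}

\begin{proof}
Let $\chi=\chi(t)$ satisfy $\hat\chi\in\q C_c^\infty(\{|\tau|>m\})$. For large $r$, consider the time Fourier transform of a spherical harmonic component of $\chi*V$. Since $V=S_+g$, it is a multiple of the outgoing Hankel solution. Since $V=S_-g$, it is also a multiple of the incoming one. These solutions are independent, so $\chi*V=0$ for large $|x|$. By Holmgren's theorem, $\chi*V=0$ outside $K_1\cup K_2$. There the time spectrum of $V$ lies in $[-m,m]$, and the first claim is Bernstein's inequality.

Moreover $\chi*(g\mathbf 1_{K_i})=\Box_m(\mathbf 1_{K_i}\,\chi*V)$, and convolution with $W$ annihilates the right side. So $W*(g\mathbf 1_{K_i})$ is a bounded free wave with time spectrum in $[-m,m]$. It is therefore independent of $x$. By \eqref{disp} and dominated convergence it tends to $0$ as $|x|\to\infty$, so it vanishes.
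\end{proof}

\section{Asymptotic profiles}\label{s4}

\subsection{Nonradiative solutions}

\begin{defi}
For $0<m\le1$, let $\q N_m(B)$ be the set of continuous finite energy solutions $U$ of \eqref{NLKG} on $\R^{1+d}$ such that $|U|\le B$, $\supp f(U)$ is $B$-thin, $W*f(U)=0$ and $U=S_+f(U)$.
\end{defi}

Applying \eqref{loc1} repeatedly to the spatial derivatives of $f(U)$, and using Moser's inequality and the equation, we see that \emph{all derivatives of $U\in\q N_m(B)$ are bounded in terms of $B$ only}. In particular, if $U\ne0$ then $f(U)$ is a nonradiative source, and we use the notation $\Gamma$, $\varrho$ for it.

A boost of speed at most $\beta$ maps $\q N_m(B)$ into $\q N_m(B')$, where $B'$ depends only on $B$, and $(E,P)$ transforms as a Lorentz vector. Indeed, the two linear identities are invariant, since they are tested by absolutely convergent integrals. Between the hyperplanes $\{t=0\}$ of the two frames the source has compact support, so the statements on the energy follow from those for free waves and the divergence theorem.

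\medskip

In the rest of this section, $0<m\le1$ and $u$ satisfies \eqref{bound}. Since $\|u(t)-u(s)\|_{L^2}\le A|t-s|$, the function $u$ has a modulus of continuity in $(t,x)$ that depends only on $A$. By Sobolev's inequality, the part of $\{u\ge1/2\}$ in any slab of unit duration is thus covered by $C(A)$ unit balls. In particular $f(u(t))$ is bounded in $W^{1,1}\cap H^1$.

Let $\psi=\partial_tu+i\omega u$, so that $\|\psi\|_{L^2}=\|\vec u\|$ and $\partial_t\psi=i\omega\psi+f(u)$. By \eqref{disp}, $e^{-it\omega}\psi(t)$ has a weak limit $\psi_+$ in $L^2$. Let $u_L$ be the free wave associated with $e^{it\omega}\psi_+$, and let $\zeta(t)=\psi(t)-e^{it\omega}\psi_+$. Then, with a weakly convergent integral,
\begin{equation}\label{duh}
\zeta(t)=e^{it\omega}\zeta(0)+\int_0^te^{i(t-s)\omega}f(u(s))\,ds=-\int_t^{+\infty}e^{i(t-s)\omega}f(u(s))\,ds .
\end{equation}
A \emph{profile} of $u$ is a locally uniform limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to+\infty$. The energy of a free wave in a unit ball tends to $0$, uniformly in the center. Hence, by \eqref{duh} and \eqref{disp}, every profile $U$ satisfies $U=S_\pm f(U)$ and $W*f(U)=0$. It also satisfies \eqref{bound} on $\R$.

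\begin{lem}\label{track}
There is $B=B(A)$, independent of $m$, such that $\supp f(u)$ is $B$-thin on some half-line $[T_0,+\infty)$, and every profile of $u$ belongs to $\q N_m(B)$.
\end{lem}

\begin{proof}
We give the proof for $u$. For a profile it is the same, with $T_0=-\infty$.

\smallskip\noindent
{\bf Step 1. Causal chains.} Let $u(t,x)\ge1$. There is $r=r(A)>0$ such that $u\ge3/4$ within distance $2r$ of $(t,x)$. Test Duhamel's formula for $u(t-r)$ against a fixed bump function of integral one supported in $\B(x,r)$. The free part contributes $o(1)$ as $t\to+\infty$. By \eqref{disp}, the times $s\le t-L$ contribute $O(1/L)$. So for $t\ge T_0$, $\supp f(u)$ contains a point $(s,y)$ with $r\le t-s\le L(A)$ and $|x-y|\le t-s$. The second formula in \eqref{duh} gives such a point in the future as well. By iteration we obtain a $1$-Lipschitz polygonal curve $X$ on $[T_0,+\infty)$, passing through $(t,x)$, whose graph meets $\supp f(u)$ in every time interval of length $L$.

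\smallskip\noindent
{\bf Step 2. The speed is less than one.} We claim that there is $n=n(A)$ such that every such curve satisfies $|X(s+n)-X(s)|\le n-1$. Linear interpolation at times spaced by $n$ then provides the tracks.

If the claim fails, then after translations and rotations we find solutions $u_n$, with masses $m_n$, and curves $X_n$ such that $X_n(nt)/n\to te_1$ on $[0,1]$. Along a subsequence, $n^d(\partial^\mu u_n\partial^\nu u_n)(nz)$ and $n^d\q L[u_n](nz)$ converge to finite measures $\mathsf G^{\mu\nu}$ and $\mathsf L$ on $(0,1)\times\R^d$. The matrix $\mathsf G$ is nonnegative and $\mathsf G-\eta\mathsf L$ is divergence free. Let $y=x-te_1$, and let $\mathsf G_0$, $\mathsf L_0$ be the restrictions of these measures to the line $y=0$. We test the conservation law against $\vartheta(t)y^i\chi(y/\delta)$, where $\chi$ is a cut-off, and let $\delta\to0$. This gives
\[
\mathsf G_0(dy^i,\cdot)=\eta(dy^i,\cdot)\,\mathsf L_0,\qquad 1\le i\le d .
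\]
The covector $dy^1$ is null, so $\mathsf G_0(dy^1,dy^1)=0$. By the Cauchy-Schwarz inequality $\mathsf G_0(dy^1,dt)=0$. Hence $\mathsf L_0=0$, and then $\mathsf G_0(dy^2,dy^2)=0$.

On the other hand, $u_n\ge3/4$ on a ball of radius $r$ about each vertex of $X_n$, while $u_n\le1/2$ on the translate of this ball by $\lambda e_2$ for some $0<\lambda\le C(A)$. So the integral of $|\partial_2u_n|^2$ over a fixed neighborhood of each vertex is bounded below, and $\mathsf G_0(dy^2,dy^2)\ne0$. This is a contradiction.
\end{proof}

\subsection{Asymptotic compactness}

The next proof uses Tao's double Duhamel argument \cite{Tao}. Lemma \ref{count} supplies the gain at high frequencies.

\begin{prop}\label{prof}
Every sequence $t_n\to+\infty$ has a subsequence for which there are nonzero profiles $U^1,\dots,U^J$, with $0\le J\le C(A)$, and points $x_n^j\in\Gamma(t_n)$, such that $|x_n^j-x_n^k|\to\infty$ for $j\ne k$ and
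\begin{equation}\label{dec}
\Big\|\vec u(t_n)-\vec u_L(t_n)-\sum_j\vec U^j(0,\cdot-x_n^j)\Big\|\to0 .
\end{equation}
Here $\Gamma$ is the skeleton of $\supp f(u)$. Moreover, if $\T_0$ denotes the tensor of the free equation and $\tilde\T:=\T[u]-\T_0[u_L]$, then
\begin{equation}\label{decT}
\tilde\T(t_n)-\sum_j\T[U^j](0,\cdot-x_n^j)\to0\quad\text{in }L^1 .
\end{equation}
\end{prop}

\begin{proof}
We may assume $T_0=0$. In this proof the constants depend on $m$. Let $\Pi$ be a real Fourier multiplier with symbol in $\q C_c^\infty$. Pairing the two formulas in \eqref{duh}, we get
\begin{multline}\label{dd}
\|\Pi\zeta(t)\|_{L^2}^2=\big(\Pi e^{it\omega}\zeta(0)\,\big|\,\Pi\zeta(t)\big)\\
-\int_0^t\!\!\int_t^{+\infty}\big(\Pi^2e^{i(s'-s)\omega}f(u(s))\,\big|\,f(u(s'))\big)\,ds'\,ds .
\end{multline}

\smallskip\noindent
{\bf Step 1. High frequencies.} Let $\Pi=\Pi_L$ localize at a large dyadic frequency $L$, and put $\tau=s'-s$. The group velocity is $1-O(L^{-2})$. By nonstationary phase in the radial variable, the kernel of $\Pi_L^2e^{i\tau\omega}$ is $O(L^d(L\sigma)^{-p})$ for every $p$, provided that
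\[
\sigma:=\big|\tau-|x|\big|\ge C(1+\tau/L^2).
\]
The pairs $(s,s')$ for which this condition holds for all $x\in\supp f(u(s'))-\supp f(u(s))$ contribute $O(L^{-1})$ to \eqref{dd}. By Lemma \ref{count}, the other pairs with $\jb\tau\sim\lambda$ form a set of measure $O(\lambda(1+\lambda/L^2))$. For them we use \eqref{dyad} and the bound on $f(u)$ in $W^{1,1}\cap H^1$: since $(d+2)/d\le7/5$, the integrand is $O(L^{-2}\min\{1,(L^{7/5}/\lambda)^{5/2}\})$. The sum over dyadic $\lambda$ is $O(L^{-3/5})$. Therefore
\[
\sup_{t\ge0}\|\Pi_L\zeta(t)\|_{L^2}\le\|\Pi_L\zeta(0)\|_{L^2}+CL^{-3/10},
\]
and the high frequencies of $\zeta$ are uniformly small.

\smallskip\noindent
{\bf Step 2. Bounded frequencies.} Along a subsequence, $\Gamma(t_n)$ stays at a bounded distance from points $x_n^j\in\Gamma(t_n)$ that diverge from each other, and $u(t_n+\cdot,x_n^j+\cdot)$ converges to a profile $U^j$. It is nonzero, since it reaches the value $1$. For each $s$,
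\[
f(u(t_n+s))-\sum_jf(U^j(s,\cdot-x_n^j))\to0\quad\text{in }L^1 .
\]
Fix $\Pi$ and take $t=t_n$ in \eqref{dd}. The first term tends to $0$, because $e^{-it\omega}\zeta(t)$ tends weakly to $0$. The integrand is $O(\jb{s'-s}^{-5/2})$, so dominated convergence applies. Let $\zeta^j=(\partial_tU^j+i\omega U^j)(0)$. Comparing the limit with the analogue of \eqref{dd} for $U^j$, we find $\|\Pi\zeta(t_n)\|_{L^2}^2\to\sum_j\|\Pi\zeta^j\|_{L^2}^2$. By Step 1 this also holds without $\Pi$. Since $\zeta(t_n,\cdot+x_n^j)$ converges weakly to $\zeta^j$, we obtain \eqref{dec}. Finally \eqref{decT} follows from \eqref{dec}, the local decay of $u_L$, and the convergence of $F(u)$.
\end{proof}

\section{Rigidity}\label{s5}

Here $B$ is again arbitrary. The main result of this section is the following Liouville theorem.

\begin{prop}\label{rig}
There is $m_2(B)\in(0,m_1(B)]$ with the following property. If $0<m\le m_2$, $U\in\q N_m(B)\setminus\{0\}$, and $\varrho(t)=O(\jb t^a)$ for every $a>0$, then $U(t,x)=Q(x-y)$ for some $Q\in\q Q_m(B)$ and $y\in\R^d$.
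\end{prop}

We first study configurations of distant, slowly moving solitons. We then prove Proposition \ref{rig} and draw two consequences.

\subsection{Slow motion of distant solitons}

\begin{defi}
Let $Q_1,\dots,Q_N\in\q Q_{m_*}(B)$, with $N\ge1$. A solution $U\in\q N_m(B)$ is \emph{$\e$-static} on an interval $I$ if for each $t\in I$ there are points $y_j$, at mutual distances at least $1/\e$, such that $U(t)\le1$ outside $\bigcup_j\B(y_j,B+1)$ and
\[
|U(t+s,y_j+x)-Q_j(x)|\le\e\qquad\text{for }|s|+|x|\le1/\e .
\]
\end{defi}

For small $\e$ the lumps can be followed continuously, so that $f(U)=\sum_jg_j$ on $I$ with $g_j$ smooth. We define the centers $x_j(t)$ by
\begin{equation}\label{center}
\int(x-x_j(t))\,g_j(t,x)\,dx=0 ,
\end{equation}
and we put $\B_j=\B(x_j(t),B+2)$. Writing $G_m'$ for the radial derivative, let
\begin{gather*}
\Theta(t):=\max_{j\ne k}\big|G_m'(|x_j(t)-x_k(t)|)\big|\qquad(\Theta:=0\text{ if }N=1),\\
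\mu(t):=\Theta(t)+\sum_j\Big(\|\partial_tU(t)\|_{L^2(\B_j)}^2+\|\partial_{tt}U(t)\|_{L^2(\B_j)}\Big).
\end{gather*}
The function $\mu$ is bounded, and $|\dot x_j|\le C\sqrt\mu$.

\begin{lem}\label{slow}
Let $m_n\to m_*\in[0,m_1]$, and let $U_n\in\q N_{m_n}(B)$ be $\e_n$-static on $(-\infty,T_n)$, with $\e_n\to0$, $0<T_n\le+\infty$, and fixed $Q_j\in\q Q_{m_*}(B)$. Let $\mu_n$ be the value of $\mu(0)$ for $U_n$. Assume that
\[
\mu_n>0,\qquad \mu\le4\mu_n\ \text{ on }(-\infty,T_n),\qquad T_n\sqrt{\mu_n}\to+\infty .
\]
Then there is $(a_1,\dots,a_N)\ne0$ such that, along a subsequence,
\[
\forall\sigma\in\R,\qquad x_j(\sigma/\sqrt{\mu_n})-x_j(0)\to\sigma a_j .
\]
If moreover $m_n=m_*$ for all $n$, then $E[U_n]>\sum_jE[Q_j]$ for large $n$ in this subsequence.
\end{lem}

\begin{proof}
We drop the index $n$ from $U$ and $m$.

\smallskip\noindent
{\bf Step 1. Time derivatives.} We have $\partial_tU=S_+(f'(U)\partial_tU)$. Repeated use of \eqref{loc1} gives $|\partial_tU|\le C\sqrt{\mu_n}$ on $(-\infty,T_n)\times\R^d$. Hence $\|\partial_{tt}f(U)\|_{L^2}\le C\mu_n$, and Lemma \ref{loc} applies to $\partial_{tt}U/\mu_n$. In particular $|\ddot x_j|\le C\mu_n$.

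Let $\tau_n=O(\mu_n^{-1/2})$, so that $T_n-\tau_n\to+\infty$, and move the origin to $(\tau_n,x_j(\tau_n))$. By \eqref{loc1}, along a subsequence $\partial_tU/\sqrt{\mu_n}\to z_1$ and $\partial_{tt}U/\mu_n\to z_2$ in $L^2_{\rm loc}$, locally uniformly in time. The other lumps do not contribute to the limit, by \eqref{loc2}. The distant past of the $j$-th lump is controlled by \eqref{ker}. Therefore
\[
z_1=S_+\big(f'(Q_j)z_1\big),\qquad z_2=S_+\big(f'(Q_j)z_2+f''(Q_j)z_1^2\big).
\]
We apply Lemma \ref{spec}$(ii)$ to $z_1$, and then to $z_2-(a_j\cdot\nabla)^2Q_j$. It gives constant vectors $a_j$, $b_j$ such that
\begin{equation}\label{z12}
z_1=-a_j\cdot\nabla Q_j,\qquad z_2=(a_j\cdot\nabla)^2Q_j-b_j\cdot\nabla Q_j .
\end{equation}
Differentiating \eqref{center}, we find $\dot x_j(\tau_n)/\sqrt{\mu_n}\to a_j$ and $\ddot x_j(\tau_n)/\mu_n\to b_j$.

\smallskip\noindent
{\bf Step 2. Newton's law.} We have $\int g_j\nabla U=\int_{\B_j}\nabla F(U)=0$ and
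\begin{equation}\label{ell}
U=G_m*f(U)-G_m*\partial_{tt}U .
\end{equation}
Since $\nabla G_m$ is odd, this gives
\[
0=\sum_{k\ne j}\int g_j\,(\nabla G_m*g_k)+\int(\nabla G_m*g_j)\,\partial_{tt}U .
\]
The function $\nabla G_m*g_j$ and its derivatives are $O(\jb{x-x_j}^{1-d})$. By \eqref{loc2} and a partition of unity, the region $|x-x_j|\ge L$ contributes to the last integral at most
\[
C\mu_n\sum_k\int_{|x-x_j|\ge L/2}|x-x_j|^{1-d}\jb{x-x_k}^{-5/4}dx\le C\mu_nL^{-1/4}.
\]
So this integral, divided by $\mu_n$, tends to $\int z_2\nabla Q_j=-M_jb_j$, where $M_j=\frac1d\|\nabla Q_j\|_{L^2}^2$. As $\tau_n$ was arbitrary,
\begin{equation}\label{newton}
M_j\ddot x_j=\sum_{k\ne j}\int g_j\,(\nabla G_m*g_k)+o(\mu_n),
\end{equation}
uniformly when $t\sqrt{\mu_n}$ stays bounded.

\smallskip\noindent
{\bf Step 3. The limiting forces vanish.} Along a subsequence, $x_j(\sigma/\sqrt{\mu_n})-x_j(0)$ converges in $\q C^1_{\rm loc}(\R)$ to a function $y_j(\sigma)$ with bounded derivative. We may also assume that, at time $0$,
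\[
\frac{x_k-x_j}{|x_k-x_j|}\to e_{jk},\qquad \frac{|G_m'(|x_k-x_j|)|}{\mu_n}\to\bar c_{jk}\ge0 .
\]
Put $\ell_{jk}(y)=e_{jk}\cdot(y_k-y_j)$. Recall that $g_j\ge0$, $G_m'<0$, and $\partial_r\log|G_m'|=-m+O(1/r)$. Then \eqref{newton} gives
\[
M_j\ddot y_j=\sum_{k\ne j}c_{jk}(\sigma)\,e_{jk},
\]
where $c_{jk}=c_{kj}$ is bounded on $\R$ and comparable to $\bar c_{jk}e^{-m_*\ell_{jk}(y(\sigma))}$.

Suppose that some $\bar c_{jk}$ is positive. Choose $\theta$ with $\theta\cdot e_{jk}\ne0$ for all $j\neq k$, and number the lumps by increasing $\theta\cdot x_j(0)$. All the forms $\ell_{jk}$ are then positive at the point $(j\theta)_j$. So the convex hull of those $\ell_{jk}$ with $\bar c_{jk}>0$ does not contain $0$. Let $\ell$ be its element of least norm for the scalar product $(\cdot|\cdot)_*$ dual to $\sum_jM_j|y_j|^2$. Then
\[
\frac{d^2}{d\sigma^2}\ell(y)=-\sum_{j<k}c_{jk}\,(\ell|\ell_{jk})_*\le-(\ell|\ell)_*\sum_{j<k}c_{jk}<0 .
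\]
If $m_*>0$, the bound on $c_{jk}$ shows that $\ell(y)$ is bounded below, which is impossible for a strictly concave function on $\R$. If $m_*=0$, the right side is at most a negative constant, which contradicts the bound on $\dot y$.

Thus all $\bar c_{jk}$ vanish, $\Theta(0)=o(\mu_n)$, and $y_j=\sigma a_j$. In \eqref{z12} with $\tau_n=0$ we have $b_j=0$. Since $\mu(0)=\mu_n$, the $a_j$ are not all zero.

\smallskip\noindent
{\bf Step 4. The energy.} Let $m=m_*>0$, so that $Q_k\le C|G_m'|$ at infinity. We work at time $0$, and write $\tilde Q_j=Q_j(\cdot-x_j)$ and $h_j=U-\tilde Q_j$. By \eqref{ell} and \eqref{center}, with norms taken in $L^2(\B_j)$,
\begin{gather*}
\big\|h_j-G_m*(f'(\tilde Q_j)h_j)\big\|_{L^2}=o(\|h_j\|_{L^2})+O(\mu_n),\\
\int(x-x_j)f'(\tilde Q_j)h_j=o(\|h_j\|_{L^2}).
\end{gather*}
Since $\int x\,f'(Q)\,a\cdot\nabla Q=-a\int f(Q)$, Lemma \ref{spec}$(i)$ and the Fredholm alternative give $\|h_j\|_{L^2(\B_j)}=O(\mu_n)$.

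Let $R=\sum_j\tilde Q_j$ and $h=U-R$. Then
\begin{multline*}
E[U]=E[R]+\tfrac12\|\partial_tU\|_{L^2}^2+\tfrac12\|\omega h\|_{L^2}^2+\int\Big(\sum_jf(\tilde Q_j)-f(R)\Big)h\\
-\int\big(F(R+h)-F(R)-f(R)h\big).
\end{multline*}
The last two integrands are supported in $\bigcup_j\B_j$, so their integrals are $O(\mu_n^2)$. Also $E[R]=\sum_jE[Q_j]+O(\Theta(0))$. By Step 3, $\Theta(0)=o(\mu_n)$ and $\|\partial_tU\|_{L^2}^2\gtrsim\mu_n$. The last claim follows.
\end{proof}

\subsection{Confined solutions}

\begin{lem}\label{uc}
Let $m_n\to0$ and let $U_n\in\q N_{m_n}(B)$ converge locally uniformly to $U\ne0$. If $\partial_tU=0$ on $\R\times H$ for some half-space $H$, then $U(t,x)=Q(x-y)$ with $Q\in\q Q_0(B)$.
\end{lem}

\begin{proof}
By \eqref{disp}, the identities $U=S_+f(U)$ and $W*f(U)=0$ hold with $m=0$. The skeleton of $U_n$ at time $0$ is covered by boundedly many unit balls, and along a subsequence each of them converges or escapes to infinity. So $f(U)$ is supported in a cone $|x|\le r_1+\beta|t|$. By Lemma \ref{anal}, $U$ is analytic in the connected set $\{|x|>T_0,\ |t|<(1+c)|x|\}$. Hence $z=\partial_tU$ vanishes there.

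Suppose that $z\ne0$. Let $(1+c)^{-1}<\beta_2<1$, and choose $x_1$ so that $\varphi=|x-x_1|^2-\beta_2^2t^2$ is positive somewhere on $\supp z$. Then $\varphi$ attains a positive maximum on $\supp z$. The corresponding level surface is timelike, and $\varphi$ is strictly convex along null lines, so this surface is strongly pseudoconvex. Since $\Box_0z=f'(U)z$, H\"ormander's uniqueness theorem \cite[Theorem 28.3.4]{Ho} shows that $z=0$ near the maximum point, a contradiction.

Thus $U=G_0*f(U)$ is stationary, and it is radial about some point. The ball $\{U>1\}$ is covered by at most $B$ unit balls, so its radius is at most $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rig}]
It suffices to show that $U$ is stationary. Assume that there are nonstationary $U_n\in\q N_{m_n}(B)$, with $m_n\to0$, that satisfy the hypothesis. By Proposition \ref{pin}, each $f(U_n)$ is supported in a cylinder. Below, constants are independent of $n$ and we pass to subsequences freely.

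\smallskip\noindent
{\bf Step 1. Removing the lumps.} We construct, by induction on $i\ge0$, decompositions
\[
f(U_n)=g_n^1+\dots+g_n^i+h_n
\]
with the following properties. The terms are nonradiative sources (or $h_n=0$), and the distances between their supports tend to infinity. Each $g_n^j$ is supported in a cylinder $\R\times\B(p_n^j,C)$. For every sequence $t_n$, every limit of $U_n(t_n+\cdot,p_n^j+\cdot)$ is a translate, by a vector of length at most $C$, of an element of $\q Q_0(B)$.

Assume that this holds at rank $i$, with $h_n\ne0$. Let $\Gamma_n$ and $K_n$ be the skeleton and the convex set attached to $h_n$ by Proposition \ref{pin}$(ii)$. The set $\Gamma_n(0)$ lies within distance $2$ of boundedly many of its points $q_k$. By a volume argument on the sphere, there is a unit vector $\theta_n$ such that $|\theta_n\cdot(q_k-q_l)|\ge c|q_k-q_l|$ for all $k,l$. Let $p_n$ be the point $q_k$ that maximizes $\theta_n\cdot q_k$. By Proposition \ref{pin}$(ii)$ at time $0$,
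\begin{equation}\label{vertex}
\forall x\in K_n,\qquad \theta_n\cdot(x-p_n)\le C-c|x-p_n| .
\end{equation}
By the same proposition at time $t$, $\Gamma_n(t)$ contains a point with $\theta_n\cdot(x-p_n)\ge-C$. By \eqref{vertex} this point is at a bounded distance from $p_n$. So $\supp h_n$ comes within a bounded distance of $(t,p_n)$ for \emph{every} $t$.

Apply Lemma \ref{band} to each term of the decomposition. The fields are uniformly bounded by \eqref{disp}. Hence $|\partial_tU_n|\le Cm_n$ on the half-space $\theta_n\cdot(x-p_n)>C$, except in the balls $\B(p_n^j,C)$, which recede from $p_n$. By Lemma \ref{uc}, for every sequence $t_n$, every limit of $U_n(t_n+\cdot,p_n+\cdot)$ is a bounded translate of an element of $\q Q_0(B)$. Consequently there are $C'$ and $L_n\to+\infty$ such that $U_n<1$ for $C'\le|x-p_n|\le L_n$ and all $t$.

Let $p_n^{i+1}=p_n$, and let $g_n^{i+1}$ be the part of $h_n$ in $|x-p_n|\le C'$. By \eqref{vertex}, the rest of $h_n$ is supported where $\theta_n\cdot(x-p_n)\le C-cL_n$. A hyperplane thus separates the two parts, and both are nonradiative by Lemma \ref{band}. This completes the induction step.

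\smallskip\noindent
{\bf Step 2. Conclusion.} By thinness, the process ends with $h_n=0$ after a bounded number $N$ of steps. The set $\q Q_0(B)$ is finite, so by continuity the soliton near $p_n^j$ does not depend on $t$. Hence $U_n$ is $\e_n$-static on $\R$ with $\e_n\to0$, and $|x_j(t)-p_n^j|\le C$ for all $t$.

Since $U_n=S_+f(U_n)$ is not stationary, $\sup\mu>0$. After a time translation, $\mu(0)\ge\frac12\sup\mu$. Lemma \ref{slow} applies with $T_n=+\infty$, and its conclusion contradicts the bound on $x_j(t)-p_n^j$.
\end{proof}

\subsection{Two consequences}

\begin{cor}[No excess energy]\label{zero}
Let $0<m\le m_2(B)$. There is $\e>0$ with the following property. If $U\in\q N_m(B)$ is $\e$-static on a half-line $(-\infty,T)$, with $Q_j\in\q Q_m(B)$, and if $E[U]\le\sum_jE[Q_j]$, then $N=1$ and $U$ is a translate of $Q_1$.
\end{cor}

\begin{proof}
We may take $T=0$. We claim that $\mu(t)=O(t^{-2})$ as $t\to-\infty$, if $\e$ is small. Otherwise this fails for solutions $U_n$ with $\e_n\to0$, and we may assume that they have the same $Q_j$. We use a doubling argument as in \cite{PQS}.

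Let $\bar\mu(t)=\sup_{s\le t}\mu(s)$, and choose $t_0<0$ with $|t_0|\sqrt{\bar\mu(t_0)}\ge10n$. Set $t_{k+1}=t_k+n/\sqrt{\bar\mu(t_k)}$, and stop at the first $k$ for which $\bar\mu(t_{k+1})\le2\bar\mu(t_k)$. The total displacement is less than $4n/\sqrt{\bar\mu(t_0)}$, so these times are negative. The process stops because $\mu$ is bounded. Take as new origin of time a point $t_*\le t_k$ with $\mu(t_*)\ge\bar\mu(t_k)/2$. Lemma \ref{slow} applies with $T_n=t_{k+1}-t_*$ and gives $E[U_n]>\sum_jE[Q_j]$, a contradiction.

It follows that $|\dot x_j|\le C/|t|$, so $\varrho(t)=O(\log|t|)$ as $t\to-\infty$. By Proposition \ref{pin}$(i)$, $\varrho(t)=O(\jb t^a)$ on all of $\R$, for every $a>0$. We conclude by Proposition \ref{rig} and the finiteness of $\q Q_m(B)$.
\end{proof}

\begin{cor}[Recurrent profiles]\label{rec}
Let $u$ satisfy \eqref{bound}, let $B=B(A)$, and assume $m\le m_2(B')$. Let $U\ne0$ be a profile of $u$. Suppose that, for some $D$, the set $\q R$ of times $T\ge0$ at which the skeleton of $U$ has diameter at most $D$ has positive lower density. Then $U$ is a translate of a soliton \eqref{sol} with $Q\in\q Q_m(B')$ and $|v|\le\beta$.
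\end{cor}

\begin{proof}
For $T\in\q R$ choose $X=X(T)\in\Gamma(T)$. The constants may now depend on $U$.

\smallskip\noindent
{\bf Step 1. The center of energy.} We claim that if $\varrho(t)=O(\jb t^a)$ with $0<a\le1$, then
\begin{equation}\label{drift}
|E\,X(T)-T\,P|\le CT^{a/2}\qquad\text{for large }T\in\q R .
\end{equation}
The first moment of the energy density may diverge, so we express the conservation law through the source, as in \cite{WF}.

Let $g=f(U)$ and $g_T=g\mathbf 1_{0<t<T}$. The free wave that has the same data as $U$ at time $T$ is $\Phi^T=S*(g\mathbf 1_{t<T})=-S*(g\mathbf 1_{t>T})$. On $[0,T]$ we have
\[
2U=\Phi^0+\Phi^T+(S_++S_-)g_T .
\]
The field $\Omega=x_i\partial_t+t\partial_i$ is antisymmetric and commutes with the symmetric operator $S_++S_-$. Hence $\iint g_T\,\Omega(S_++S_-)g_T=0$. Since $g\,\Omega U=\Omega F(U)$, we get
\begin{equation}\label{fok}
2\Big[\int x_iF(U)\,dx\Big]_0^T=\iint g_T\,\Omega\Phi^0+\iint g_T\,\Omega\Phi^T .
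\end{equation}
Write $\Omega=\Omega'+X_i\partial_t+T\partial_i$, where $\Omega'$ is the boost centered at $(T,X)$. The free energy and momentum pairings of $U$ with $\Phi^T$ tend to $0$ as $t\to-\infty$. Integrating their derivatives, we obtain
\[
\int_{-\infty}^T\!\int g\,\partial_t\Phi^T=2E+2\int F(U(T)),\qquad \int_{-\infty}^T\!\int g\,\partial_i\Phi^T=-2P_i .
\]
Also $\int(x_i-X_i)F(U(T))=O(1)$. So \eqref{fok} becomes $2(EX_i-TP_i)=O(1)-I_1-I_2+I_3$, with
\begin{gather*}
I_1=\iint g_T\,\Omega\Phi^0,\qquad I_2=\iint g_T\,\Omega'\Phi^T,\\
I_3=\int_{-\infty}^0\int g\,(X_i\partial_t+T\partial_i)\Phi^T .
\end{gather*}

We represent $\Phi^0$ by the source before time $0$, and $\Phi^T$ by the source after time $T$. Each $I_k$ is then an integral over pairs $(t,x),(t',x')\in\supp g$ on opposite sides of time $0$ or of time $T$. Such pairs satisfy $|x-x'|\le C+\beta|t-t'|$. Apart from a bounded range of $t$, which contributes $O(1)$ by the energy bound, we may therefore use \eqref{ker} and the formula
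\[
\Omega\big[k((t-t')^2-|x-x'|^2)\big]=2k'\cdot(tx_i'-t'x_i).
\]
At a time at distance $s$ from $0$ (resp. from $T$), the source lies within $Cb(s)$ of $0$ (resp. of $X$), where $b(s)=\min\{1+s,(T+s)^a\}$. Hence
\[
|I_1|+|I_2|\lesssim1+\int_0^T\!\!\int_0^\infty\frac{b(s)s'+b(s')s}{(1+s+s')^{7/2}}\,ds'\,ds\lesssim T^{a/2}.
\]
In $I_3$ we have $|t-t'|\ge T$, and the kernel is $O(T^a|t-t'|^{-5/2})$. So $|I_3|\lesssim T^{a-1/2}\le T^{a/2}$. This proves \eqref{drift}. The argument is valid in every Lorentz frame.

\smallskip\noindent
{\bf Step 2. The rest frame.} The case $a=1$ of \eqref{drift} always applies, and gives $|P|\le\beta|E|$. Suppose that $E=0$, so that $P=0$. Let $\chi$ be a cut-off equal to $1$ on $\B(0,2)$, and consider $\int\chi(x/T)\,x_i\T^{0i}[U]\,dx$ for $0\le t\le T$, with $T\in\q R$ large. This quantity is $o(T)$ at $t=0$. At $t=T$ it equals $X\cdot P+o(T)=o(T)$, by Proposition \ref{prof} applied to $U$: the free part is zero and there is a single profile, located at $X$. By finite speed of propagation, the energy norm of $U(t)$ in $|x|\ge2T$ is $o(1)$. The conservation law therefore gives $\int_0^T\int\sum_i\T^{ii}=o(T)$. But
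\[
d\,\T^{00}+\sum_i\T^{ii}=d\,|\partial_tU|^2+|\nabla U|^2 ,
\]
and the integral of the right side over $[0,T]\times\R^d$ is at least $cT$. Hence $E\ne0$.

We now apply the boost of velocity $v=P/E$. The new solution lies in $\q N_m(B')$ and has $P=0$ and $E\ne0$. For $T\in\q R$, the source is contained in the cone $|x-X|\le C+\beta|t-T|$. Along a track the old and new times are related by a bi-Lipschitz map. So the recurrence assumption still holds in the new frame.

\smallskip\noindent
{\bf Step 3. Iteration.} In this frame, suppose that $\varrho(t)=O(\jb t^a)$. By \eqref{drift}, $\varrho(T)=O(T^{a/2})$ on a set of positive lower density. By Proposition \ref{pin}$(i)$, $\varrho(t)=O(\jb t^{a/2})$ on $\R$. Starting from $a=1$, we reach every $a>0$, and Proposition \ref{rig} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{MT}}\label{s6}

Let $B=B(A)$ be given by Lemma \ref{track}, and let $m_0=m_2(B')$. Fix $m\le m_0$ and a solution $u$ satisfying \eqref{bound}. The tensor $\tilde\T$ of Proposition \ref{prof} is divergence free and bounded in $L^\infty_tL^1_x$.

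\medskip\noindent
{\bf Step 1. Resolution along a sequence.} Let $\Phi(t,x)=t\phi(x/t)$, where $\phi\in\q C_c^\infty$ and $\phi(y)=|y|^2/2$ for $|y|\le2$. Set
\[
\q M(t):=\int\tilde\T^{0\nu}\partial_\nu\Phi\,dx,\qquad\text{so that}\quad\q M'(t)=\int\tilde\T^{\mu\nu}\partial_\mu\partial_\nu\Phi\,dx .
\]
Both $\q M$ and $t\q M'$ are bounded. So there is $T_n\to+\infty$ with $\q M(2T_n)-\q M(T_n)\le o(1)$.

The set $\q S(t)=\{x\mid u(s,x)\ge1/2\text{ for some }|s-t|\le B\}$ is covered by boundedly many unit balls. Let $\theta_n(k)$ be the proportion of times $t\in[T_n,3T_n]$ at which two points of $\q S(t)$ are at a distance in $[2^k,2^{k+1})$. Then $\sum_{k\ge0}\theta_n(k)\le C$, and we may assume that $\theta_n(k)$ converges for each $k$. Given $\delta>0$, there are thus $k_0$ and $k_n\to+\infty$ such that $\sum_{k_0\le k\le k_n}\theta_n(k)\le\delta$ for large $n$. Let $\q B_n$ be the set of times counted in this sum, and
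\[
\q G_n:=\big\{t\in[T_n,2T_n]\ \big|\ |\q B_n\cap[t,t+T]|\le T/2\text{ for all }0<T\le T_n\big\}.
\]
By the Hardy-Littlewood maximal inequality, $|[T_n,2T_n]\setminus\q G_n|\le C\delta T_n$.

Let $U\ne0$ be a profile along a sequence $t_n\in\q G_n$. If $t_n+t\notin\q B_n$ for infinitely many $n$, then the skeleton of $U$ at time $t$ has diameter at most $2^{k_0}+2B$. By Fatou's lemma, such times fill at least half of every interval $[0,T]$. By Corollary \ref{rec}, $U$ is a soliton.

For a soliton, the conservation law gives $\int\T^{\mu\nu}dx=E\,b^\mu b^\nu$ with $b=(1,v)$, and $E=\frac\gamma d\|\nabla Q\|_{L^2}^2$ is bounded below. Hence, by \eqref{decT},
\[
t_n\q M'(t_n)=\sum_jE[U^j]\,\big|v_j-x_n^j/t_n\big|^2+o(1).
\]
By the choice of $T_n$, we can pick $t_n\in\q G_n$ with $t_n\q M'(t_n)\le C\delta+o(1)$. Now let $\delta\to0$. The set $\q Q_m(B')$ is finite and $|v_j|\le\beta$. A diagonal argument gives $t_n\to+\infty$, solitons $R_1,\dots,R_N$ built on $(Q_j,v_j)$, and points $x_n^j$ diverging from each other, such that
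\begin{equation}\label{seq}
\Big\|\vec u(t_n)-\vec u_L(t_n)-\sum_j\vec R_j(0,\cdot-x_n^j)\Big\|\to0,\qquad \frac{x_n^j}{t_n}\to v_j .
\end{equation}

\medskip\noindent
{\bf Step 2. The exit time.} The function
\[
\mathbf d(t):=\inf_{y_1,\dots,y_N}\Big(\Big\|\vec u(t)-\vec u_L(t)-\sum_j\vec R_j(0,\cdot-y_j)\Big\|+\sum_{j<k}\frac1{|y_j-y_k|}\Big)
\]
is continuous, and $\mathbf d(t_n)\to0$. We have to show that $\mathbf d(t)\to0$.

A profile is determined by its Cauchy data. By compactness, for every $\kappa>0$ there is therefore $\e>0$ with the following property. If $t$ is large and $\mathbf d(t)\le\e$, then almost minimizing points $y_j(t)$ are at mutual distances at least $1/\kappa$, we have $u(t)\le1/2$ outside $\bigcup_j\B(y_j(t),C)$, and
\begin{equation}\label{near}
|u(t+s,y_j(t)+x)-R_j(s,x)|\le\kappa\qquad\text{for }|s|+|x|\le1/\kappa .
\end{equation}
On an interval where $\mathbf d\le\e$, the points can thus be labeled so that
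\begin{equation}\label{speed}
|y_j(t+s)-y_j(t)-sv_j|\le\kappa'\qquad(0\le s\le1),
\end{equation}
where $\kappa'\to0$ as $\e\to0$.

Suppose that $\mathbf d$ does not tend to $0$. For every small $\e$ there is then a first time $t_n'>t_n$ with $\mathbf d(t_n')=\e$. By Proposition \ref{prof} and \eqref{seq}, we must have $N\ge1$ and $t_n'-t_n\to+\infty$. By \eqref{seq} and \eqref{speed}, $|y_j(t)-v_jt|\le2\kappa't$ on $[t_n,t_n']$ for large $n$.

\medskip\noindent
{\bf Step 3. Lyapunov functional.} Let $\lambda_j(t,x)=\gamma_j(t-v_j\cdot x)$ and $\lambda=\min_j\lambda_j$. By the reverse Cauchy-Schwarz inequality, $\lambda=\lambda_j$ in a conic neighborhood of the ray $x=v_jt$, $t>0$. Let $\chi$ be an even mollifier on $\R^{1+d}$ with small support, and for $z=(t,x)$ with $t>0$ put
\[
\Psi(z):=\int\chi(z')\,\lambda(z-tz')\,dz' .
\]
Then $\Psi$ is concave, $|\partial^p\Psi|\le Ct^{1-|p|}$ for $|p|\ge1$, and $\Psi=\lambda_j$ in a conic neighborhood of the $j$-th ray. We take $\e$ so small that, on $[t_n,t_n']$, the set $\{u\ge1\}$ lies well inside these neighborhoods. Let
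\[
\q F[u]:=\int\T^{0\nu}[u]\,\partial_\nu\Psi\,dx .
\]
The conservation law gives
\[
\frac d{dt}\q F[u]=\int\partial_\mu\partial_\nu\Psi\,\partial^\mu u\,\partial^\nu u-\int\q L\,\partial^\mu\partial_\mu\Psi .
\]
The first term is nonpositive. On the support of the Hessian of $\Psi$, $u$ solves the free equation, so $\q L=\frac14\partial^\mu\partial_\mu(u^2)$ there. Two integrations by parts yield
\[
\q F[u](t_n')\le\q F[u](t_n)+C/t_n .
\]
The same inequality holds for $u_L$ and $\T_0$ between any two large times, so the corresponding bounded functional has a limit. Subtracting, we get
\begin{equation}\label{lyap}
\int\tilde\T^{0\nu}\partial_\nu\Psi\,dx\,\Big|_{t=t_n'}\le\int\tilde\T^{0\nu}\partial_\nu\Psi\,dx\,\Big|_{t=t_n}+o(1).
\end{equation}

\medskip\noindent
{\bf Step 4. Conclusion.} Apply Proposition \ref{prof} to the sequence $t_n'$. The profiles $U^i$ induce a partition of $\{1,\dots,N\}$ into nonempty sets $J_i$, according to which points $y_j(t_n')$ stay at a bounded distance from their centers. The velocities $v_j$, $j\in J_i$, have a common value $v$. Let $\hat U^i\in\q N_m(B')$ be the profile $U^i$ seen in the frame of velocity $v$. Then $E[\hat U^i]=\gamma(E[U^i]-v\cdot P[U^i])$. By \eqref{decT}, the inequality \eqref{lyap} becomes
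\begin{equation}\label{sum}
\sum_iE[\hat U^i]\le\sum_{j=1}^NE[Q_j].
\end{equation}

Since $t_n'-t_n\to+\infty$, the description \eqref{near} passes to $U^i$ for all $t\le0$. The source of $U^i$ lies in a timelike cone, so $\hat U^i$ is $C\kappa$-static on a half-line $(-\infty,T)$, with solitons $(Q_j)_{j\in J_i}$. If $\e$ is small, Corollary \ref{zero} shows that
\[
E[\hat U^i]\ge\sum_{j\in J_i}E[Q_j],
\]
with equality only if $J_i=\{j\}$ and $\hat U^i$ is a translate of $Q_j$. By \eqref{sum}, equality holds for every $i$. So the profiles $U^i$ are translates of the solitons $R_j$, and \eqref{dec} gives $\mathbf d(t_n')\to0$. This contradicts $\mathbf d(t_n')=\e$.

Hence $\mathbf d(t)\to0$. We set $x_j(t)=y_j(t)$, and \eqref{speed} gives $x_j(t)/t\to v_j$. Theorem \ref{MT} is proved. \qed

\appendix

\section{On assumption (B)}\label{Ap}

We justify the two statements made about the family \eqref{fc}.

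Let $y(r,a)$ be the regular radial solution of $\Delta y+h(y)=0$ with $y(0,a)=a>0$. The set of $a$ for which $y$ becomes negative is open. On this set $y$ is harmonic for large $r$, so $y_\infty(a)=\lim_{r\to\infty}y(r,a)$ is a smooth function of $a$. The solutions $Q$ in (B), for $f=f_c$, are the functions $1+y(\cdot,a)/c$ with $y_\infty(a)=-c$. The regular radial solution of the linearized equation is $\partial_ay$, and it tends to $y_\infty'(a)$. So (B) holds if and only if $-c$ is a regular value of $y_\infty$. By Sard's theorem this is the case for almost every $c$.

Assume now that $h$ is convex, with $h(s)=s-1$ for $s\ge2$. Let $Q$ be as in (B), put $b=Q(0)-1$, and let $r_1$ be defined by $Q(r_1)=1$. Since $f_c$ is nondecreasing, $r^2f_c(Q(r))\le2d\,b$ for $r\le r_1$. Since $Q=(r_1/r)^{d-2}$ for $r\ge r_1$,
\[
d-2=-r_1Q'(r_1)=r_1^{2-d}\int_0^{r_1}f_c(Q)\,r^{d-1}dr\le\frac{2d\,b}{d-2}.
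\]
So $b$ is bounded below, independently of $c$. As $c\to+\infty$, the function $(Q-1)/b$ therefore converges in $\q C^1_{\rm loc}$ to the radial solution of $\Delta\theta+\theta_+=0$ with $\theta(0)=1$. This solution crosses zero transversally and has a negative limit at infinity. The potentials $f_c'(Q)$ are supported in a fixed ball and converge boundedly a.e. to $\mathbf 1_{\theta>0}$. Hence the radial solution of $\Delta\phi+f_c'(Q)\phi=0$ with $\phi(0)=1$ converges uniformly to $\theta$. For large $c$ it does not tend to $0$ at infinity, which is (B).

\end{document}
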